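\documentclass[11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\arccosh}{arccosh}
\DeclareMathOperator{\arcsinh}{arcsinh}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hyp}{\mathbb H}

\begin{document}

\title{Homology systoles of hyperbolic surfaces with cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Parlier proved that the systole and the homology systole have the same maximum among hyperbolic surfaces of genus $g$ with $n\le 1$ cusps, and different maxima when $n\ge 25g$. In this note the equality is extended to all $n\neq 2$, provided homology is taken in the punctured surface. For the non-separating systole, the two maxima are shown to differ by at most $28\sqrt n$ in every genus, which is the optimal order, and to be distinct once $n\ge Cg^{2/3}$. The last statement rests on a construction of closed surfaces with systole at least $\frac43\log g-C$ in every genus.
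\end{abstract}

\maketitle

\section{Introduction}

The systole $\sys(S)$ of a complete orientable hyperbolic surface $S$ of finite area is the length of its shortest closed geodesic. Throughout, $S$ has genus $g\ge1$ and $n\ge 0$ cusps, so this geodesic is simple, and $\Sigma$ is the closed surface obtained by filling in the cusps. By Mumford's compactness theorem \cite{Mu}, the systole has a maximum $\sys_{g,n}$ in each signature, written $\sys_g$ when $n=0$. The study of maximal surfaces goes back to Schmutz Schaller \cite{Sc93}, who showed in \cite{Sc94} that for $n\ge2$
\begin{equation}\label{eq:schmutz}
\sys_{g,n}\le 4\arccosh\frac{6g-6+3n}{n},
\end{equation}
with equality for the principal congruence subgroups of $\mathrm{PSL}_2(\Z)$. More on the dependence on $n$ can be found in \cite{BMP,FP}. For closed surfaces, area gives $\sys_g\le 2\log(4g-2)$, and Buser and Sarnak \cite{BS} obtained $\sys_g\ge\frac43\log g-C$ along a sparse sequence of genera. The known lower bounds in every genus are weaker. The coefficient of $\log g$ was shown to be positive in \cite{BS}, and was then raised to $\frac{19}{120}$ by Katz and Sabourau \cite{KS2}, to $\frac29$ by Liu and Petri \cite{LP}, and recently to $1$ by Cai \cite{Cai}.

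The homology systole $\sys^h(S)$ is the length of the shortest non-separating simple closed geodesic, or equivalently of the shortest loop that is non-trivial in $H_1(\Sigma;\Z)$. Denote its maximum by $\sys^h_{g,n}$. Parlier \cite{Pa} proved that $\sys_{g,n}=\sys^h_{g,n}$ for $n\le1$ and that $\sys_{g,n}<\sys^h_{g,n}$ for $n\ge25g$. He left open the case $n=2$ and asked at which $n$ the equality first fails.

The aim of this note is to extend Parlier's theorem to any number of cusps, in two ways. The first starts from the observation that $\sys$ takes the cusps into account while $\sys^h$ ignores them. Label the cusps, fix $0\le q\le n$, and let $\Sigma_q$ be $S$ with all but the first $q$ cusps filled in. Let $\sys_{[q]}(S)$ be the length of the shortest simple closed geodesic that bounds neither a disk nor a once-punctured disk in $\Sigma_q$. Let $\sys^h_{[q]}(S)$ be the length of the shortest such geodesic that is also non-trivial in $H_1(\Sigma_q;\Z)$. Thus $\sys_{[n]}=\sys$ and $\sys^h_{[0]}=\sys^h$.

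\begin{theorem}\label{thm:exact}
In every signature and for every $q\ne2$, the functions $\sys_{[q]}$ and $\sys^h_{[q]}$ have the same maximum, and attain it at the same surfaces. In particular, for $n\ne2$, a surface is maximal for $\sys$ if and only if it is maximal for the systole of $H_1(S;\Z)$, that is, for $\sys^h_{[n]}$.
\end{theorem}

Parlier's theorem is the case $q=n\le1$. The second extension keeps his two functions and bounds the gap between their maxima independently of the genus.

\begin{theorem}\label{thm:gap}
In every signature,
$$0\le \sys^h_{g,n}-\sys_{g,n}\le 28\sqrt n .$$
More precisely, for $g\ge2$ and $n\ge1$,
$$\sys_g-2\log(2n)\le\sys_{g,n}\le\sys^h_{g,n}\le\sys_g+10\sqrt{2\pi n}.$$
\end{theorem}

In particular $\sys^h_{g,n}/\sys_{g,n}\to1$ when $g\to\infty$ and $n=o(\log^2g)$. The order $\sqrt n$ cannot be improved: Buser's hairy tori give $\sys^h_{1,k^2}\ge 2k\arcsinh 1$ (see \cite[Section 3]{Pa}), while $\sys_{1,n}$ is bounded. In section \ref{sec:two} the gap is shown to vanish for $n=2$ and $g\le3$.

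In the other direction, the gap opens much earlier than $n=25g$. This is shown in section \ref{sec:many}, together with the bound on closed surfaces that it requires.

\begin{theorem}\label{thm:many}
There is a universal constant $C$ such that
\begin{enumerate}
\item $\sys_g\ge\frac43\log g-C$ for every $g\ge2$;
\item $\sys^h_{g,n}>\sys_{g,n}$ for every $g\ge1$ and every $n\ge Cg^{2/3}$.
\end{enumerate}
\end{theorem}

We do not determine all the signatures with $\sys_{g,n}=\sys^h_{g,n}$. In particular, exact equality for $n=2$ and $g\ge4$ remains open.

\section{Proof of Theorem \ref{thm:exact}}

The plan is that of \cite{Pa}: a short null-homologous curve is shown to miss the homology systoles, and is then made longer. Systoles need not be distance realizing when $n\ge2$, so the disjointness requires a different argument.

In this section a simple closed curve is \emph{essential} if it bounds neither a disk nor a once-punctured disk in $\Sigma_q$, and homology is that of $\Sigma_q$. Non-separating curves are essential and are not null-homologous. We write $|c|$ for the length of $c$. We use the following form of the length expansion lemma, obtained by inserting thin strips on both sides of $\delta$ (see \cite[Lemma 2.2]{Pa} and \cite{Pa05,PT}).

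\begin{lemma}\label{lem:lel}
Let $\delta$ be a separating simple closed geodesic on $S$. There are surfaces arbitrarily close to $S$ on which $\delta$, and every simple closed geodesic disjoint from $\delta$, is strictly longer than on $S$.
\end{lemma}

Only finitely many geodesics have length below a given bound. So if $\delta$ crosses none of the curves realizing $\sys^h_{[q]}(S)$, a small deformation of this kind increases $\sys^h_{[q]}$.

\begin{lemma}\label{lem:max}
The function $\sys^h_{[q]}$ attains its supremum.
\end{lemma}

\begin{proof}
Every pants decomposition contains a non-separating curve, so $\sys^h_{[q]}\le B$ for a constant $B=B(g,n)$, by Bers' theorem \cite{Bu}. Fix a surface $S_0$. By the collar lemma there is $0<\varepsilon_0<\sys(S_0)$ such that a geodesic crossing a simple closed geodesic of length at most $\varepsilon_0$ is longer than $B+1$.

For $0<\varepsilon\le\varepsilon_0$, let $S_\varepsilon$ maximize $\sys^h_{[q]}$ on the compact set $\{\sys\ge\varepsilon\}$. Suppose that $S_\varepsilon$ has a systole $\delta$ of length at most $\varepsilon_0$. As $\sys^h_{[q]}(S_\varepsilon)\ge\sys(S_0)>\varepsilon_0$, the curve $\delta$ separates. It crosses no geodesic of length at most $B+1$, so Lemma \ref{lem:lel} increases both $\sys$ and $\sys^h_{[q]}$, a contradiction. Hence every $S_\varepsilon$ lies in $\{\sys\ge\varepsilon_0\}$, and $S_{\varepsilon_0}$ is a global maximum.
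\end{proof}

The next lemma is related to the results of Fanoni and Parlier on intersections of systoles \cite[Section 3]{FP}.

\begin{lemma}\label{lem:disjoint}
Let $q\ne2$. If $\delta$ realizes $\sys_{[q]}(S)$ and is null-homologous, and $\gamma$ realizes $\sys^h_{[q]}(S)$, then $\gamma$ and $\delta$ are disjoint.
\end{lemma}

\begin{proof}
Suppose that they cross. They form no bigon in $\Sigma_q$. Otherwise, replacing the longer side of an innermost bigon by the shorter one and passing to the geodesic of $S$ would shorten $\gamma$ or $\delta$ within its class in $\Sigma_q$.

The curve $\delta$ cuts $\Sigma_q$ into a piece $W$ of positive genus without punctures and a piece $W'$ containing all $q$ punctures. It cuts $\gamma$ into arcs that lie alternately in $W$ and $W'$. Given such an arc $c$, let $d,d'$ be the arcs of $\delta$ between its endpoints, with $|d|\le|d'|$. We call $c\cup d$ and $c\cup d'$ the \emph{closures} of $c$. They are homologous up to sign. We will show that they are null-homologous for every $c$. Summing over the arcs then shows that $\gamma$ is null-homologous, a contradiction.

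If a closure is not essential, the disk it bounds cannot contain $\delta$, so it lies on the same side of $\delta$ as $c$. As there are no bigons, this disk contains a puncture. Therefore both closures are essential when $c\subset W$. When $c\subset W'$, at least one of them is essential, for otherwise $W'$ would be a twice-punctured disk. An essential closure has corners, so it is strictly longer than $|\delta|=|d|+|d'|$. This gives
\begin{equation}\label{eq:arcs}
|c|>|d'|\ge|\delta|/2\quad\text{if } c\subset W,\qquad\qquad |c|>|d|\quad\text{if } c\subset W'.
\end{equation}

Let $c\subset W'$. If $\gamma$ has at least two arcs in $W$, then $|\gamma|-|c|>|\delta|$ by \eqref{eq:arcs}. If it has only one, that arc has the same endpoints as $c$, and $|\gamma|-|c|>|d'|$. Either way both closures of $c$ are shorter than $\gamma$, so an essential one must be null-homologous.

Now let $c\subset W$. Then $|\gamma|-|c|>|d|$: apply \eqref{eq:arcs} to a second arc in $W$ if there is one, and to the unique arc in $W'$ if not. So $c\cup d$ is essential and shorter than $\gamma$, hence null-homologous.
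\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
Let $S$ be maximal for $\sys^h_{[q]}$. If $\sys_{[q]}(S)<\sys^h_{[q]}(S)$, a curve realizing $\sys_{[q]}(S)$ is null-homologous, hence separating, and Lemmas \ref{lem:disjoint} and \ref{lem:lel} contradict maximality. So the two functions agree at every maximum of $\sys^h_{[q]}$. Since $\sys_{[q]}\le\sys^h_{[q]}$ everywhere, the theorem follows.
\end{proof}

\section{Proof of Theorem \ref{thm:gap}}

We regard cusps as cone points of angle $0$ and estimate the cost of removing them. Let $\Sigma$ have genus $g\ge2$. A \emph{cone metric} is a hyperbolic metric $h$ on $\Sigma\setminus P$, with $P$ finite, for which each $p\in P$ is a cusp ($\theta_p=0$) or a cone point of angle $\theta_p\in(0,2\pi)$. Put $\kappa_p=2\pi-\theta_p$ and
$$m(h)=\sum_{p\in P}\kappa_p=\area(h)-4\pi(g-1).$$
Let $s(h)$ be the infimum of the lengths of the loops in $\Sigma\setminus P$ that are non-contractible in $\Sigma$.

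\begin{proposition}\label{prop:cone}
Every cone metric satisfies $s(h)\le\sys_g+10\sqrt{m(h)}$.
\end{proposition}

We argue by contradiction. Set
$$F(h)=s(h)-10\sqrt{m(h)},\qquad \nu(h)=\sum_{p\in P}\lceil\kappa_p/\pi\rceil,$$
and suppose that $F(h_0)>\sys_g$. Let $\mathcal C$ be the set of cone metrics with $\nu\le\nu(h_0)$. Both $|P|$ and the area are bounded on $\mathcal C$. We begin by maximizing $F$; a similar use of conformal compactness appears in \cite{KS1}.

\begin{lemma}\label{lem:exists}
The function $F$ attains its supremum on $\mathcal C$, and does so at a metric without cusps and with $m>0$.
\end{lemma}

\begin{proof}
Take a maximizing sequence $h_j$ with $F(h_j)\ge F(h_0)$, so that $s(h_j)\ge\sys_g$. Write $h_j=e^{2\phi_j}\sigma_j$, with $\sigma_j$ a smooth hyperbolic metric on $\Sigma$. We have $\Delta\phi_j=e^{2\phi_j}-1$ away from the singular points, where $\phi_j\to+\infty$. So $\phi_j\ge0$ by the maximum principle.

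By the length-area inequality, a non-contractible annulus in $(\Sigma,\sigma_j)$ has modulus at most $\area(h_j)/s(h_j)^2$. By the collar lemma, $\sys(\sigma_j)$ is therefore bounded below. After applying diffeomorphisms and passing to a subsequence, $\sigma_j\to\sigma$ smoothly and the singular sets converge to a finite set $P$. The Ahlfors--Schwarz lemma bounds $\phi_j$ from above on compact subsets of $\Sigma\setminus P$. By elliptic regularity, a further subsequence converges smoothly there to some $\phi\ge0$.

The metric $h=e^{2\phi}\sigma$ is hyperbolic on $\Sigma\setminus P$. An isolated singularity of a conformal metric of curvature $-1$ is a cusp or a cone point \cite{Ni}. The angles are at most $2\pi$ because $\phi\ge0$, so after discarding the smooth points $h$ is a cone metric. A loop in $\Sigma\setminus P$ eventually avoids the singularities of $h_j$, so $s(h)\ge\limsup s(h_j)$.

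Let $D$ be a small disk around $p\in P$, and let $\kappa_j(D)$ be the sum of the $\kappa$'s of $h_j$ in $D$. By Gauss--Bonnet, $\kappa_j(D)-\area_{h_j}(D)\to\kappa_p-\area_h(D)$. Fatou's lemma then gives $\kappa_p\le\liminf\kappa_j(D)$. Hence $m(h)\le\liminf m(h_j)$ and $\nu(h)\le\nu(h_0)$, and $h$ maximizes $F$ on $\mathcal C$. Since $F(h)>\sys_g$, we have $m(h)>0$.

Suppose that $h$ has a cusp. A geodesic loop based deep in the cusp bounds a monogon containing it, with interior angle $\alpha<\pi$. Remove the monogon and fold the loop in half onto itself. The cusp is replaced by two cone points with $\kappa=\alpha$ and $\kappa=\pi$, so $\nu$ is unchanged and $m$ decreases. A non-contractible loop that meets the fold must leave the former cusp neighborhood, so it is longer than $s(h)$ if the fold is deep enough. Thus $s$ does not decrease and $F$ increases, a contradiction.
\end{proof}

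From now on $h$ is this metric, $m=m(h)$, and
$$\lambda=5/\sqrt m.$$
The systoles of $h$, meaning the shortest non-contractible loops of $\Sigma$, avoid $P$ because the cone angles are less than $2\pi$. They are simple closed geodesics. They are finite in number, as they form a compact family and closed geodesics are isolated in negative curvature. Two of them meet at most once. Otherwise two common points would cut them into four arcs, and the shortest of these would form with the two arcs of the other systole two loops with corners, of length at most $s(h)$ and not both contractible.

Choose a triangulation of $\Sigma$ by hyperbolic triangles such that the points of $P$ are vertices and the systoles are unions of edges. Let $x^0$ be the vector of its edge lengths. Every nearby vector $x=(x_E)$ defines a piecewise hyperbolic metric $h_x$, with angle $\theta_v(x)$ at the vertex $v$.

On $\Hyp^2$, the solutions of $\nabla^2u=u\,h$ are the restrictions of linear forms to the hyperboloid. Their normal derivative along a geodesic is constant. Any real values $u_v$ at the vertices therefore extend uniquely to a continuous function $u$ on $\Sigma$ that solves this equation in each triangle. For an edge $E$, let $J_E(u)$ be the sum of the inward normal derivatives of $u$ in the two adjacent triangles. Since $\Delta u=2u$ in each triangle, Green's formula gives
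\begin{equation}\label{eq:green}
\int_\Sigma\big(|\nabla u|^2+2u^2\big)=-\sum_EJ_E(u)\int_Eu .
\end{equation}
We also have, at $x^0$,
\begin{equation}\label{eq:angles}
\sum_vu_v\,\frac{\partial\theta_v}{\partial x_E}=J_E(u).
\end{equation}
To see this, take a triangle with sides $E_i$ of length $x_i$, opposite angles $\alpha_i$ and altitudes $H_i$. Differentiating the cosine law gives
$$\frac{\partial\alpha_1}{\partial x_1}=\frac1{\sinh H_1},\qquad\frac{\partial\alpha_2}{\partial x_1}=-\frac{\cos\alpha_3}{\sinh H_2},\qquad\frac{\partial\alpha_3}{\partial x_1}=-\frac{\cos\alpha_2}{\sinh H_3}.$$
These are the inward normal derivatives along $E_1$ of the three functions $\sinh d(\cdot,E_i)/\sinh H_i$, where $d(\cdot,E_i)$ is the distance to the line through $E_i$. The $i$-th function is the solution equal to $1$ at the $i$-th vertex and to $0$ at the other two, so \eqref{eq:angles} follows by linearity.

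The next lemma is a version of the eutaxy of maximal surfaces \cite{Sc93,Bav}. The function it produces is the support function of a polyhedral surface in Minkowski space; such surfaces are dual to weighted geodesic graphs, as in Fillastre and Seppi \cite{FS}.

\begin{lemma}\label{lem:u}
There are weights $\mu_\gamma\ge0$ on the systoles, with $\sum\mu_\gamma=1$, and a function $u$ as above such that $u_p\ge\lambda$ for all $p\in P$, $J_E(u)=-\mu_\gamma$ if $E$ lies on the systole $\gamma$, and $J_E(u)=0$ for all other edges.
\end{lemma}

\begin{proof}
If $\sum u_v\,d\theta_v=0$ at $x^0$, then $u=0$ by \eqref{eq:angles} and \eqref{eq:green}. So the forms $d\theta_v$ are independent, and
$$Z=\{x:\theta_v(x)=2\pi\text{ for all }v\notin P\}$$
is a submanifold near $x^0$, consisting of cone metrics.

For a systole $\gamma$ of $h$ and $x\in Z$, let $\ell_\gamma(x)$ be the translation length of the holonomy of $\gamma$ in $h_x$. This function is smooth. It is a lower bound for the $h_x$-length of any loop homotopic to $\gamma$ in $\Sigma\setminus P$. In particular $\ell_\gamma\le\sum_{E\subset\gamma}x_E$, with equality at $x^0$, so $d\ell_\gamma=\sum_{E\subset\gamma}dx_E$ on $T_{x^0}Z$. As $x\to x^0$, systoles of $h_x$ subconverge to systoles of $h$, and are then homotopic to them in $\Sigma\setminus P$. Hence $s(h_x)\ge\min_\gamma\ell_\gamma(x)$ for $x\in Z$ near $x^0$.

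The differential of $-10\sqrt{m(h_x)}$ on $T_{x^0}Z$ is $\lambda\sum_{p\in P}d\theta_p$, and increasing the cone angles does not increase $\nu$. By maximality, no vector of $T_{x^0}Z$ makes all of the forms
$$d\ell_\gamma+\lambda\sum_{p\in P}d\theta_p\quad(\gamma\text{ a systole}),\qquad d\theta_p\quad(p\in P)$$
positive. By Gordan's theorem, a non-trivial combination of them with coefficients $\mu_\gamma\ge0$ and $a_p\ge0$ vanishes on $T_{x^0}Z$. So there are real numbers $u_v$, with $u_p=a_p+\lambda\sum\mu_\gamma$ for $p\in P$, such that
$$\sum_\gamma\mu_\gamma\sum_{E\subset\gamma}dx_E+\sum_vu_v\,d\theta_v=0$$
on the whole space of edge lengths. The $\mu_\gamma$ are not all zero, because the $d\theta_v$ are independent. Normalize their sum to be $1$ and apply \eqref{eq:angles}.
\end{proof}

\begin{lemma}\label{lem:bounds}
The function $u$ satisfies $\int_\Sigma u^2\le\frac12$, and $|\nabla u|\le u$ in every triangle.
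\end{lemma}

\begin{proof}
Near a point $z\notin P$, consider $u+\frac12\sum_{\gamma\ni z}\mu_\gamma\sinh d(\cdot,\gamma)$. It is given by a linear form in each triangle, and its normal derivatives match across the edges. So it is given by a single linear form. It follows that along a unit speed geodesic avoiding $P$, the restriction $f$ of $u$ satisfies
\begin{equation}\label{eq:ode}
f''=f-\sum\mu_\beta\sin\psi\;\delta_t .
\end{equation}
The sum is over the transverse crossings with systoles $\beta$, at time $t$ and angle $\psi$, and $\delta_t$ is the Dirac mass.

Integrate \eqref{eq:ode} around a systole $\gamma$. It meets every other systole at most once, so $\int_\gamma u\le\sum_\beta\mu_\beta=1$. By \eqref{eq:green},
$$2\int_\Sigma u^2\le\sum_\gamma\mu_\gamma\int_\gamma u\le1.$$

From a point inside a triangle, the geodesic rays in all but countably many directions avoid $P$. Along such a ray $e^{-t}(f+f')$ is non-increasing by \eqref{eq:ode}, and it tends to $0$ because $u$ and $\nabla u$ are bounded. Thus $f(0)+f'(0)\ge0$ for a dense set of directions, which gives $|\nabla u|\le u$.
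\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cone}]
Let $0<t<\lambda/e$. Except for finitely many $t$, the level set $\{u=t\}$ is regular in each triangle, misses the vertices and is transverse to the edges. Let $U$ be the union of the components of $\{u\ge t\}$ that meet $P$. It contains all of $P$. Inside the triangles, $\partial U$ has geodesic curvature $-u/|\nabla u|$ with respect to $U$. Its corners are convex because $J_E(u)\le0$. With
$$I(t)=\int_{\{u=t\}}\frac u{|\nabla u|}\ \ge\ |\partial U|,$$
the Gauss--Bonnet formula gives
\begin{equation}\label{eq:gb}
m\le\area(U)+I(t)+2\pi\chi(U).
\end{equation}

Let $D$ be a component of $U$ that is a disk, and let $y$ be a maximum of $u$ on $D$. Then $u(y)\ge\lambda$. Away from the systoles and $P$ we have $\Delta u=2u>0$ on $D$, and $u$ is continuous at $P$. By the maximum principle, $y$ lies on a systole $\gamma$. The curve $\gamma$ is not contained in $D$. Since $|\nabla u|\le u$, the arc of $\gamma\cap D$ through $y$ has length at least $2\log(\lambda/t)\ge2$. Either arc of $\partial D$ with the same endpoints can replace it without changing the homotopy class of $\gamma$ in $\Sigma$, so $|\partial D|\ge4$.

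Only disks contribute positively to $\chi(U)$, so $\chi(U)\le I(t)/4$. Thus \eqref{eq:gb} becomes
$$m\le\area\{u\ge t\}+\Big(1+\frac\pi2\Big)I(t).$$
Multiply by $t$ and integrate over $0<t<\lambda/e$. The coarea formula and Lemma \ref{lem:bounds} give
$$\frac{m\lambda^2}{2e^2}\le\frac12\int_\Sigma u^2+\Big(1+\frac\pi2\Big)\int_\Sigma u^2\le\frac{3+\pi}4 .$$
So $m\lambda^2<23$, whereas $m\lambda^2=25$ by definition. This is the required contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
The case $n=0$ is contained in Theorem \ref{thm:exact}. For $g=1$, Loewner's inequality gives $(\sys^h_{1,n})^2\le\frac2{\sqrt3}\,2\pi n$, which is enough. So let $g\ge2$ and $n\ge1$.

By Theorem \ref{thm:exact} with $q=0$, there is a surface on which every simple loop that is non-contractible in $\Sigma$ has length at least $\sys^h_{g,n}$. The same then holds for all such loops, simple or not. This surface is a cone metric with $m=2\pi n$, and Proposition \ref{prop:cone} gives $\sys^h_{g,n}\le\sys_g+10\sqrt{2\pi n}$.

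For the lower bound, let $X$ be a closed surface with systole $\sys_g$, and set $r=\frac12\sys_g-\log(2n)$. We may assume $r>0$. The total area of $n$ disks of radius $r$ is less than
$$n\pi e^r\le\pi(2g-1)<\area(X),$$
so $X$ contains $n$ points at mutual distance at least $r$. Remove them. By the Schwarz lemma, the complete hyperbolic metric of the punctured surface dominates that of $X$. Consider a simple closed geodesic of this metric. If it is non-contractible in $X$, its length is at least $\sys_g$. If not, it lifts to a curve in $\Hyp^2$ that surrounds two points at distance at least $r$, and its length is at least $2r$. Hence $\sys_{g,n}\ge\sys_g-2\log(2n)$.

Finally, $10\sqrt{2\pi n}+2\log(2n)\le28\sqrt n$.
\end{proof}

\section{Surfaces with two cusps}\label{sec:two}

We need two facts on horoball neighborhoods of cusps, from \cite[Lemma 2.1 and Remark 2.2]{FP}.
\begin{enumerate}
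\item[(H1)] If a geodesic of length $\ell$ bounds a pair of pants with two cusps, their horoballs of area $2\cosh(\ell/4)$ are tangent along the geodesic arc joining the cusps in the pair of pants.
\item[(H2)] If $\sys(S)=\ell>2\arcsinh1$, each open horoball of area $2\cosh(\ell/2)+2$ is embedded, and those of area $2\cosh(\ell/4)$ are pairwise disjoint.
\end{enumerate}

\begin{proposition}\label{prop:two}
If $\sys_{g,n}\le4\arccosh2$, then $\sys_{g,n}=\sys^h_{g,n}$. In particular, $\sys_{g,2}=\sys^h_{g,2}$ for $g\le3$.
\end{proposition}

\begin{proof}
Let $S$ be maximal for $\sys^h$, and suppose that a systole $\delta$ has length $\ell<\sys^h(S)$. We show that $\ell>4\arccosh2$.

By Theorem \ref{thm:exact} with $q=0$, the curve $\delta$ bounds a disk $D$ in $\Sigma$. By Lemma \ref{lem:lel}, it crosses a homology systole $\gamma$. Let $c$ be an arc of $\gamma$ in $D$. Either arc of $\delta$ with the same endpoints can replace $c$ without changing the class of $\gamma$ in $H_1(\Sigma)$, so $c$ is no longer than either of them. The two closures of $c$ thus have corners and length at most $\ell$, so each surrounds a single cusp. It follows that $D$ is a pair of pants with two cusps, and that $\gamma$ crosses the arc joining them.

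Next, $\gamma$ avoids the closed horoballs of area $4$. To see this, normalize a cusp so that its stabilizer is generated by $A:z\mapsto z+1$. Let $G\in\mathrm{SL}_2(\R)$ be any representative of $\gamma$, with trace $\tau>2$ and lower left entry $k\ne0$. The elements $GA^{\pm1}$ have traces $\tau\pm k$ and are homologous to $\gamma$ in $\Sigma$. So $|\tau\pm k|\ge\tau$, which forces $|k|\ge2\tau$. The axis of $G$ is then a half-circle of radius $\sqrt{\tau^2-4}/(2|k|)<\frac14$, as claimed. By (H1) we get $2\cosh(\ell/4)>4$, and the first statement follows.

Now let $S$ have two cusps and systole $\ell>4\arccosh2=2\arccosh7$. By (H2), the two horoballs of area $2\cosh(\ell/2)$ give two open disks in $\Sigma$. These cannot cover $\Sigma$, as the cup product on $H^1(\Sigma)$ is non-trivial. At a point outside both, parabolic as well as hyperbolic elements have displacement at least $\ell$. So $S$ contains an embedded disk of area $2\pi(\cosh(\ell/2)-1)>12\pi$. Since $\area(S)=4\pi g$, we get $g\ge4$.
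\end{proof}

\section{Surfaces with many cusps}\label{sec:many}

Theorem \ref{thm:many} is proved by taking connected sums of a bounded number of congruence surfaces. The first lemma says that connected sums cost nothing. It should be compared with the gluing inequalities of Akrout and Muetzel \cite{AM}, which involve a factor $\frac12$.

\begin{lemma}\label{lem:sum}
For $g_1,g_2\ge2$, we have $\sys_{g_1+g_2}\ge\min(\sys_{g_1},\sys_{g_2})$.
\end{lemma}

\begin{proof}
Let $L$ be the minimum. Puncture a maximal surface of each genus once. By the Schwarz lemma, both resulting hyperbolic surfaces have $\sys^h\ge L$. Replace each cusp by a boundary geodesic of length $\varepsilon$, keeping the other Fenchel--Nielsen coordinates fixed, and glue the two boundaries together.

As $\varepsilon\to0$, the geodesics crossing this curve become arbitrarily long. Any other non-separating simple closed geodesic is non-separating in one of the two pieces and stays out of the collar of the gluing curve. There the metrics converge in the bi-Lipschitz sense to those of the punctured surfaces. Hence $\sys^h_{g_1+g_2,0}\ge L$, and Parlier's theorem (Theorem \ref{thm:exact} with $n=0$) concludes the proof.
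\end{proof}

The second lemma follows Brooks' method for closing up cusps \cite{Br}, but gives an additive error instead of a multiplicative one.

\begin{lemma}\label{lem:fill}
There is a universal constant $C_0$ such that $\sys_{g,n}\le\sys_g+C_0$ for all $g\ge2$ and all $n$.
\end{lemma}

\begin{proof}
Let $S$ have systole $\ell$, which we may assume to be large. Put $w=2\cosh(\ell/4)$ and $R=\log(w/\pi)=\ell/4+O(1)$. By (H2), the horoballs of area $w$ are embedded and disjoint. Each carries the metric $d\rho^2+(\pi e^\rho)^2d\vartheta^2$, with $\rho<R$ and $\vartheta\in\R/\Z$.

Fix a smooth function $\eta:\R\to[0,1]$, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[-\frac12,\infty)$. In each horoball, discard the part $\rho<0$ and replace $\pi e^\rho$ by
$$\pi e^\rho\big(1-\eta(\rho-R)e^{-2\rho}\big).$$
For $\rho\le R-1$ this equals $2\pi\sinh\rho$, so the cusp becomes a hyperbolic disk. We obtain a smooth metric $h$ on $\Sigma$ of curvature $-1+O(e^{-2R})$. By the Ahlfors--Schwarz lemma, the hyperbolic metric conformal to $h$ is at least $(1-O(e^{-2R}))h$. It is therefore enough to show that a systole $\gamma$ of $h$ has length at least $\ell-O(1)$.

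We may assume that $\gamma$ has $h$-length at most $\ell$. Where $\rho\ge1$, lengths in $S$ exceed $h$-lengths by a factor of at most $1+2e^{-2\rho}$. Outside the disks $\{\rho\le R/2\}$, the total excess along $\gamma$ is thus at most $2\ell e^{-R}=O(1)$.

Each visit of $\gamma$ to one of these disks is a geodesic chord, and is followed by a segment of length at least $R/2-1$ going outwards. So there are $O(1)$ visits. If $t$ is the arclength on a chord, measured from the point nearest to the center, then $\rho\ge|t|$. The part of the chord with $\rho\ge1$ therefore has excess at most $2\int e^{-2|t|}dt=2$. Replace the part with $\rho<1$, if there is one, by an arc of the circle $\rho=1$, of length at most $\pi e$ in $S$.

The result is a loop in $S$ which is non-contractible in $\Sigma$, and so has length at least $\ell$. Its length exceeds the $h$-length of $\gamma$ by $O(1)$.
\end{proof}

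We also need a form of Hua's theorem on sums of cubes of primes, due to Wei and Wooley \cite[Theorem 1.1, with $k=3$ and $s=13$]{WW}. For any fixed $\varepsilon>0$, every sufficiently large odd integer $M$ can be written as $p_1^3+\dots+p_{13}^3$ with primes satisfying $|p_i-Y|\le Y^{4/5+\varepsilon}$, where $Y=(M/13)^{1/3}$.

\begin{proof}[Proof of Theorem \ref{thm:many}]
For a prime $p\ge7$, the congruence surface $\Hyp^2/\Gamma(p)$ has $(p^2-1)/2$ cusps and genus
$$g_p=\frac{p^3-6p^2-p+30}{24}.$$
Traces in $\Gamma(p)$ are congruent to $2$ modulo $p^2$, so its systole is at least $4\log p-1$. For $1\le j\le(p^2-1)/4$, it has a double cover with non-trivial monodromy around exactly $2j$ cusps. This cover has genus $2g_p-1+j$, and its systole is no smaller. By Lemma \ref{lem:fill},
\begin{equation}\label{eq:pieces}
\sys_k\ge4\log p-1-C_0\qquad\text{for } k=g_p\text{ and for }k=2g_p-1+j .
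\end{equation}

Let $g$ be large, and define $T$ by $24g=15T^3$. Choose a prime $p_0\sim T$, and an odd integer $M$ within distance $1$ of $24(g-2g_{p_0})+75T^2$. Then $M\sim13T^3$, so $M=p_1^3+\dots+p_{13}^3$ with primes $p_i\sim T$. It follows that
$$24\sum_{i=1}^{13}g_{p_i}=M-78T^2+o(T^2)=24(g-2g_{p_0})-3T^2+o(T^2).$$
Hence
$$g=g_{p_1}+\dots+g_{p_{13}}+(2g_{p_0}-1+j)$$
for an integer $j\sim T^2/8$, which lies between $1$ and $(p_0^2-1)/4$. By \eqref{eq:pieces} and Lemma \ref{lem:sum},
$$\sys_g\ge4\log T-O(1)=\tfrac43\log g-O(1).$$
Enlarging the constant to cover the remaining genera proves (1).

For (2), puncturing a maximal closed surface gives $\sys^h_{g,n}\ge\sys_g$ when $g\ge 2$, by the Schwarz lemma. Together with \eqref{eq:schmutz}, this gives for $n\ge2$
\begin{equation}\label{eq:lower}
\sys^h_{g,n}-\sys_{g,n}\ge\sys_g-4\log\Big(6+\frac{12g}n\Big).
\end{equation}
By (1), there are $g_0$ and $C$ such that the right-hand side is positive for $g\ge g_0$ and $n\ge Cg^{2/3}$. If we also take $C\ge25g_0^{1/3}$, the genera $g<g_0$ are covered by Parlier's bound $n\ge25g$ \cite[Proposition 3.1]{Pa}.
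\end{proof}

Between $n\approx\log^2g$ and $n\approx g^{2/3}$ we do not know whether the two maxima are asymptotically equal. Each end of this range is tied to a question about closed surfaces.

At the lower end, attaching a hairy torus through a thin neck gives $\sys^h_{g+1,n}\ge\sys_g$ for some $n=O(\log^2g)$. By Lemma \ref{lem:fill}, asymptotic equality for such $n$ would imply $\sys_{g+1}\ge(1-o(1))\sys_g$, which does not seem to be known.

At the upper end, \eqref{eq:lower} shows that a bounded gap for $n\le g^{2/3}$ would imply Schmutz Schaller's conjecture $\sys_g\le\frac43\log g+O(1)$ \cite{Sc98}. A proof of the conjecture is claimed in the preprint \cite{BM}. We make no use of it, since its Proposition 3.3 with $f=\frac9{10}\log$ appears to contradict \cite{BS}. If the conjecture holds, Theorem \ref{thm:many} determines $\sys_g$ up to an additive constant in every genus.

\begin{thebibliography}{BMP14}

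\bibitem[AM16]{AM} H. Akrout and B. Muetzel, \emph{Construction of hyperbolic Riemann surfaces with large systoles}, J. Geom. 107 (2016); arXiv:1305.5510.

\bibitem[BMP14]{BMP} F. Balacheff, E. Makover and H. Parlier, \emph{Systole growth for finite area hyperbolic surfaces}, Ann. Fac. Sci. Toulouse Math. 23 (2014); arXiv:1201.3468.

\bibitem[Bav97]{Bav} C. Bavard, \emph{Systole et invariant d'Hermite}, J. Reine Angew. Math. 482 (1997), 93--120.

\bibitem[BM26]{BM} J. Benavides Luna and P. G. P. Murillo, \emph{Systole and kissing number of closed hyperbolic surfaces}, arXiv:2611.24824.

\bibitem[Bro99]{Br} R. Brooks, \emph{Platonic surfaces}, Comment. Math. Helv. 74 (1999), 156--170.

\bibitem[Bus92]{Bu} P. Buser, \emph{Geometry and spectra of compact Riemann surfaces}, Birkh\"auser, 1992.

\bibitem[BS94]{BS} P. Buser and P. Sarnak, \emph{On the period matrix of a Riemann surface of large genus}, Invent. Math. 117 (1994), 27--56.

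\bibitem[Cai26]{Cai} Y. Cai, \emph{A note on surfaces with large systoles}, arXiv:2608.26660.

\bibitem[FP15]{FP} F. Fanoni and H. Parlier, \emph{Systoles and kissing numbers of finite area hyperbolic surfaces}, Algebr. Geom. Topol. 15 (2015), 3409--3433.

\bibitem[FS17]{FS} F. Fillastre and A. Seppi, \emph{Generalization of a formula of Wolpert for balanced geodesic graphs on closed hyperbolic surfaces}, arXiv:1711.03429.

\bibitem[KS19]{KS1} M. Katz and S. Sabourau, \emph{Systolically extremal nonpositively curved surfaces are flat with finitely many singularities}, arXiv:1904.00730.

\bibitem[KS25]{KS2} M. Katz and S. Sabourau, \emph{Logarithmic systolic growth for hyperbolic surfaces in every genus}, Proc. Amer. Math. Soc. 153 (2025).

\bibitem[LP23]{LP} M. Liu and B. Petri, \emph{Random surfaces with large systoles}, arXiv:2312.11428.

\bibitem[Mum71]{Mu} D. Mumford, \emph{A remark on Mahler's compactness theorem}, Proc. Amer. Math. Soc. 28 (1971), 289--294.

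\bibitem[Nit57]{Ni} J. Nitsche, \emph{\"Uber die isolierten Singularit\"aten der L\"osungen von $\Delta u=e^u$}, Math. Z. 68 (1957), 316--324.

\bibitem[PT10]{PT} A. Papadopoulos and G. Th\'eret, \emph{Shortening all the simple closed geodesics on surfaces with boundary}, Proc. Amer. Math. Soc. 138 (2010), 1775--1784.

\bibitem[Par05]{Pa05} H. Parlier, \emph{Lengths of geodesics on Riemann surfaces with boundary}, Ann. Acad. Sci. Fenn. Math. 30 (2005), 227--236.

\bibitem[Par12]{Pa} H. Parlier, \emph{The homology systole of hyperbolic Riemann surfaces}, Geom. Dedicata 157 (2012), 331--338; arXiv:1010.0358.

\bibitem[Sch93]{Sc93} P. Schmutz, \emph{Riemann surfaces with shortest geodesic of maximal length}, Geom. Funct. Anal. 3 (1993), 564--631.

\bibitem[Sch94]{Sc94} P. Schmutz, \emph{Congruence subgroups and maximal Riemann surfaces}, J. Geom. Anal. 4 (1994), 207--218.

\bibitem[Sch98]{Sc98} P. Schmutz Schaller, \emph{Geometry of Riemann surfaces based on closed geodesics}, Bull. Amer. Math. Soc. 35 (1998), 193--214.

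\bibitem[WW15]{WW} B. Wei and T. D. Wooley, \emph{On sums of powers of almost equal primes}, Proc. Lond. Math. Soc. 111 (2015), 1130--1162; arXiv:1409.3450.

\end{thebibliography}

\end{document}
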